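\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{float,algorithm,algpseudocode}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tO}{\tilde{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\title{\bf Faster rounding, sampling, and volume computation\\ for polytopes with many constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the arithmetic cost of putting a polytope $K\subseteq\R^n$ into near-isotropic position,
when $K$ is given by $m$ inequalities and $rB\subseteq K\subseteq RB$.
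Mangoubi and Vishnoi solved this problem in $\tO(mn^{4.5})$ operations, and later work lowered the
exponent of $n$ to about $3.58$. We show that, for every fixed $\alpha>0$,
$\tO(mn^{1.5+\alpha}+n^{C_\alpha})$ operations suffice, where $C_\alpha$ depends only on $\alpha$.
Thus, once $m$ exceeds a fixed (large) power of $n$, rounding costs about as much as testing
$n^{0.5+\alpha}$ points for membership one at a time.
We also estimate the volume to a factor $1+\delta$ in
$\tO(mn^{1.5+\alpha}+(mn^{1+\alpha}+n^{C_\alpha})\delta^{-2})$ operations, and generate independent
uniform samples at an amortized cost of $\tO(mn^{0.5+\alpha}+n^{C_\alpha})$ each.
The main ingredient is a new anti-concentration theorem: in any family of affine functions with
polynomially separated gradients, only $\mathrm{poly}(n)$ members have a non-negligible chance of
being nearly maximal at a logconcave random point.
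\end{abstract}

\tableofcontents

\section{Introduction}

Isotropic rounding is the usual first stage of algorithms that sample from a convex body or
estimate its volume, and it is often the most expensive one. Following \cite{MV}, a distribution
on $\R^n$ with mean $\mu$ and covariance $\Sigma$ is in \emph{$a$-isotropic position} if
$a^{-2}I_n\preceq\Sigma\preceq a^2I_n$ and $|\mu|\le a/10$. A convex body is in this position if
its uniform distribution is. We write $B$ for the Euclidean unit ball.

\begin{problem}[\bf Rounding a polytope]\label{problem}
The input is $A\in\R^{m\times n}$, $b\in\R^m$ and $r,R>0$, where $K=\{x:Ax\le b\}$ satisfies
$rB\subseteq K\subseteq RB$. Find $\hat\Sigma$ and $\hat\mu$ for which
$\hat\Sigma^{-1/2}(K-\hat\mu)$ is in $2$-isotropic position.
\end{problem}

The algorithm of Lov\'asz and Vempala \cite{LV06} uses $\tO(n^4)$ membership queries, each costing
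$O(mn)$ operations. Mangoubi and Vishnoi \cite{MV} obtained $\tO(mn^{4.5})$ operations with a ball
walk that postpones checking distant inequalities. Jia, Laddha, Lee and Vempala \cite{JLLV} reduced
the number of queries to $\tO(n^{3.5})$ and answered them by fast matrix multiplication.
Recently, Liu, Peng, Stepin and Tang \cite{LPST} proved that $\tilde\Theta(n^3)$ queries are
necessary and sufficient. So simulating a general membership-oracle algorithm costs about $mn^3$
operations even if each query is answered in $O(m)$ operations.

We go well below this when the number of constraints is large. For linear programming, the goal in
this regime is to minimize the coefficient of $m$ while allowing an additive term that depends only
on $n$ \cite{Clarkson,BLSS}. Our main result has this form. Throughout, $\tO$ hides a constant
depending on $\alpha$ and a fixed power of the logarithms of $m$, $R/r$, $1/\epsilon$ and the other
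displayed parameters.

\begin{theorem}[\bf Main theorem: rounding a polytope]\label{thm:main}
For every $\alpha>0$ there are a constant $C_\alpha$ and a randomized algorithm that, given
$\epsilon\in(0,1)$, solves Problem \ref{problem} with probability at least $1-\epsilon$ in
\[
\tO\big(mn^{1.5+\alpha}+n^{C_\alpha}\big)
\]
arithmetic operations.
\end{theorem}

For $m\ge n^{C_\alpha}$ this improves the main theorem of \cite{MV} by a factor $n^{3-\alpha}$,
under the same hypotheses and with the same conclusion. For small $\alpha$ it improves the best
bound in Table \ref{table} by more than $n^2$.

The result has two limitations. First, our $C_\alpha$ is large, at least exponential in $1/\alpha$,
and we claim no improvement when $m$ is a small power of $n$. Second, the bound exceeds the input
size $mn$ by a factor $n^{0.5+\alpha}$, which we were not able to remove (see Remark \ref{rem:gap}).

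\begin{table}[H]
\centering\small
\begin{tabular}{|l|c|}
\hline
Algorithm & arithmetic operations\\ \hline
Hit-and-run and annealing \cite{LV06} & $mn^5$\\ \hline
Ball walk with postponed checks \cite{MV} & $mn^{4.5}$\\ \hline
Reflected dynamics \cite{LPST}, with queries answered directly & $mn^4$\\ \hline
Ball walk and fast matrix multiplication \cite{JLLV} & $mn^{3.58}$\\ \hline
{\bf Algorithms \ref{alg:sample} and \ref{alg:round} (this paper)} & $mn^{1.5+\alpha}+n^{C_\alpha}$\\ \hline
\end{tabular}
\caption{\small Bounds for Problem \ref{problem}, without logarithmic factors. The exponent in
\cite{JLLV} is $\omega(1,1,3.5)-1$, where $\omega$ is the exponent of rectangular matrix
multiplication. We evaluate it with the bounds of \cite{Uznanski,ABZ}.}
\label{table}
\end{table}

\paragraph{Application to volume computation.}
Our algorithm follows a Gaussian cooling schedule, so it also estimates volume. The corresponding
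bounds are $\tO(mn^{4.5}+mn^4\delta^{-2})$ in \cite{MV} and $\tO(mn^{3.58}\delta^{-2})$ in \cite{JLLV}.

\begin{corollary}[\bf Volume]\label{cor:volume}
Let $K$ be as in Problem \ref{problem}, and let $\alpha>0$ and $\epsilon,\delta\in(0,1)$.
With probability at least $1-\epsilon$, one can compute $\mathrm{Vol}(K)$ to within a factor
$1+\delta$ in $\tO\big(mn^{1.5+\alpha}+(mn^{1+\alpha}+n^{C_\alpha})\delta^{-2}\big)$ operations.
\end{corollary}

\paragraph{Application to sampling.}
In \cite{MV}, one \emph{step} of the Markov chain costs less than reading the input. For large $m$
we obtain this for an entire \emph{sample}, in the amortized sense and with no warm start.
Barrier methods such as \cite{GSTY}, which costs $\tO(m^2n^{\omega-1})$ per sample with
$\omega=\omega(1,1,1)$, are suited to the opposite regime of small $m$.

\begin{corollary}[\bf Sampling]\label{cor:sampling}
Let $K$ be as in Problem \ref{problem}, and let $\alpha>0$, $\epsilon\in(0,1)$ and $p\ge n$.
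In an expected $\tO\big(p\,(mn^{0.5+\alpha}+n^{C_\alpha})\big)$ operations, one can generate $p$
points whose joint law is within total variation (TV) distance $\epsilon$ of that of $p$
independent uniform points in $K$.
\end{corollary}

\paragraph{Key technical ideas.}
We use a Markov chain whose steps are so long that only about $n^{\alpha}$ of them are needed from
a warm start. Each step is itself a sampling problem, with a cost of $\mathrm{poly}(n)$ per
inequality. We show that all but a very small fraction of the inequalities can be dropped from this
problem, because each dropped inequality is locally implied by another one. The inequalities to
drop are found for $n$ chains at once by one matrix product. Skipping inequalities on the strength
of an anti-concentration bound is the idea of \cite{MV}. Fast matrix multiplication was used for
polytope walks in \cite{JLLV}, and solving on a subset of the constraints and then verifying the
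answer goes back to Clarkson \cite{Clarkson}. The new ingredient is Theorem \ref{thm:contenders}.

\section{Our algorithms}\label{sec:algorithms}

\paragraph{Notation.}
We count operations on real numbers. Comparisons, integer parts, elementary functions, and uniform
or Gaussian draws have unit cost. We assume $n\ge2$, $r=1$ and $\alpha\le1$, and we discard zero
rows of $A$. Since $K$ is bounded, $m>n$. We identify a distribution with its density and write
$\gamma$ for the standard Gaussian density. Square roots of covariance matrices may be replaced by
Cholesky factors, since isotropic position is invariant under rotations.

Given a finite family of affine functions $\ell_j(x)=a_j\cdot x-b_j$, we call $j$ an
\emph{$h$-contender at $y$} if
\[
\ell_j(y)\ \ge\ \ell_{j'}(y)-h\,|a_j-a_{j'}|\qquad\text{for all } j'.
\]

\paragraph{Two subroutines.}
We use the following known algorithms as black boxes.

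\begin{lemma}[Logconcave sampling \cite{GLS,LV06b,KV}]\label{lem:blackbox}
There are a universal constant $c_0\ge1$ and an algorithm with the following guarantee. Let
$D\ge3$. Let $P\subseteq DB$ be the intersection of a given ball with $s\ge1$ given halfspaces,
and suppose that $P$ contains some ball of radius $1/D$. Let $Q$ be a convex quadratic whose
coefficients are at most $D$ in absolute value. Then the algorithm returns a point within TV
distance $1/D$ of the density proportional to $e^{-Q}1_P$, using $O(s(n\log D)^{c_0})$ operations.
\end{lemma}

\noindent
Here the ellipsoid method supplies an inner ball, and any polynomial-time sampler with a rounding
stage does the rest. We always stop this algorithm when its budget is spent, even if its hypotheses
fail.

\begin{lemma}[Tall matrix products]\label{lem:mm}
For every $\eta>0$ there is a $C$ such that, for $N\ge n$, an $m\times n$ matrix can be multiplied
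by an $n\times N$ matrix in $O_\eta(N(mn^\eta+n^C))$ operations.
\end{lemma}

\noindent
Indeed, $\omega(s,1,1)-s\to1$ as $s\to\infty$ \cite{LR}; in fact
$\omega(s,1,1)\le s+1+\frac1{4s}$ for $s\ge1$ \cite{Uznanski,ABZ}. Fix an integer $s$ with
$\omega(s,1,1)<s+1+\eta$, and cut the product into blocks of shape $n^s\times n\times n$.

\paragraph{Parameters.}
Let $p\ge n$ be the number of samples wanted; for rounding, $p=n$. Set
\begin{gather*}
\eta=\alpha/3,\qquad \epsilon_0=\Big(\frac{\epsilon}{mpR}\Big)^{c_1},\qquad
\Lambda=\log\frac1{\epsilon_0},\qquad N=\lceil c_2\,p\Lambda^{c_2}\rceil,\qquad \zeta=n^{-2c_0-3},\\
k=\lceil c_2\Lambda\rceil,\qquad \kappa=4(k+1)^{3/2},\qquad h=\frac{n^{-\eta}}{2000\,\kappa},\qquad
\sigma=\frac{h}{6\sqrt\Lambda},\\
T=\lceil c_2\Lambda^2/\sigma^2\rceil,\qquad \rho=10^4\sqrt n\,\Lambda,\qquad
\lambda_i=\frac{n}{\epsilon_0}\Big(1+\frac1{\sqrt n}\Big)^{-i}.
\end{gather*}
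Let $i^\star$ be the first $i$ with $\lambda_i\le\epsilon_0/R^2$, and let
$\pi_i\propto e^{-\lambda_i|x|^2}1_K$. Then $T=\tO(n^{2\eta})$ and $i^\star=\tO(\sqrt n)$.
We first fix a large universal constant $c_2$. We then fix a universal $c_1$ so large that
\begin{equation}\label{eq:small}
N,\ T,\ i^\star,\ \rho,\ 1/\sigma,\ 1/\zeta,\ m,\ R,\ 1/\epsilon\ \le\ \epsilon_0^{-1/100},
\end{equation}
and that the universal constants in our error estimates obey the same bound.

\paragraph{Algorithm 1 (Sampling).}
This algorithm advances many points toward a target $\pi\propto e^{-q}1_K$, where $q$ is a convex
quadratic. It first rounds the normals of the inequalities and groups nearby normals into
\emph{cells}. The rounded normals are used only to choose which inequalities to keep. For
$y\in\R^n$, let $\Gamma_y$ be the measure with density $\exp(-q(x)-|x-y|^2/2\sigma^2)$. For
$S\subseteq[m]$, let $K_S\supseteq K$ be the polyhedron defined by the original inequalities with
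indices in $S$. Steps \ref{step:propose} and \ref{step:redo} use Lemma \ref{lem:blackbox} with
$D=\epsilon_0^{-3}$.

\begin{algorithm}[H]
\caption{Sampling}\label{alg:sample}
\textbf{input:} $K=\{x:a_j\cdot x\le b_j,\ j\in[m]\}$, a convex quadratic $q$, and $N'$ points,
where $n\le N'\le N$
\begin{algorithmic}[1]
\State Scale the inequalities so that $|a_j|=1$. Round each entry of $a_j$ to the nearest multiple
of $\zeta/n$ to get $\tilde a_j$, and put $\tilde\ell_j(x)=\tilde a_j\cdot x-b_j$.
\State For each distinct value of $\tilde a_j$, keep one index with the smallest $b_j$. Call the
set of kept indices $J_0$.
\State Draw a $k\times n$ matrix $\Pi$ with independent $\mathcal N(0,2/k)$ entries.
\For{each power of two $\Delta\in[\zeta/n,12]$ and each $s\in\{0,\dots,k\}$}
\State Tile $\R^k$ by a grid of half-open cubes of side $(k+1)\Delta$ with a vertex at
$s\Delta(1,\dots,1)$.
\State Partition $J_0$ by the cube containing $\Pi\tilde a_j$. Each part is a cell of
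\emph{width} $(k+1)^{3/2}\Delta$.
\EndFor
\For{$t=1$ to $T$, and for all the points $x$ simultaneously}
\State Set $y=x+\sigma\xi$ with a fresh $\xi\sim\mathcal N(0,I_n)$.
\State Compute $\tilde\ell_j(y)$ for all $j\in J_0$. \Comment{one matrix product}
\State Let $S(y)$ be the set of $j\in J_0$ such that, for every cell $\mathcal C$ containing $j$,
\Statex \qquad\qquad $\tilde\ell_j(y)\ge\max_{j'\in\mathcal C}\tilde\ell_{j'}(y)-h\cdot\mathrm{width}(\mathcal C)$.
\State Draw $x$ from $\Gamma_y$ conditioned on $K_{S(y)}\cap\rho B$.\label{step:propose}
\State Test whether $x\in K$. \Comment{one matrix product}
\State If $x\notin K$, reject it and draw $x$ from $\Gamma_y$ conditioned on $K\cap\rho B$.\label{step:redo}
\EndFor
\State \textbf{output:} the $N'$ points
\end{algorithmic}
\end{algorithm}

\paragraph{Algorithm 2 (Rounding).}
This algorithm moves two groups of points along $\pi_0,\dots,\pi_{i^\star}$, in the manner of
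\cite{LV06,CV}. The \emph{frame} of a group is the coordinate system
$x\mapsto\hat\Sigma^{-1/2}(x-\hat\mu)$, where $\hat\mu$ and $\hat\Sigma$ are its empirical mean and
covariance. (We abort if $\hat\Sigma$ is singular.) Each group moves in the frame of the other, so
that the transition kernel is independent of the points it is applied to.

\begin{algorithm}[H]
\caption{Rounding}\label{alg:round}
\textbf{input:} $A$, $b$, $R$, $\epsilon$, $p$
\begin{algorithmic}[1]
\State Let $\mathcal X$ and $\mathcal X'$ each consist of $N$ independent draws from
$\mathcal N(0,I_n/2\lambda_0)$.
\For{$i=1$ to $i^\star$}
\State In the frame of $\mathcal X'$, update $\mathcal X$ by Algorithm \ref{alg:sample} with target $\pi_i$.
\State In the frame of $\mathcal X$, update $\mathcal X'$ by Algorithm \ref{alg:sample} with target $\pi_i$.
\EndFor
\State \textbf{output:} $\mathcal X$, with its empirical mean $\hat\mu$ and covariance $\hat\Sigma$
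\end{algorithmic}
\end{algorithm}

\section{Technical overview of our main result: Theorem \ref{thm:main}}

\paragraph{Rounding with few matrix products.}
By Lemma \ref{lem:mm}, evaluating all the inequalities at $n$ points costs little more than
evaluating them at one point. Annealing has $\tO(\sqrt n)$ phases, and each needs $\tO(n)$ samples.
It therefore suffices to find a sampler that reads $A$ only about $n^{2\eta}$ times per phase.
The proximal sampler with step $\sigma\approx n^{-\eta}$ mixes in that many steps. However, each
step must sample a Gaussian restricted to $K$, at a cost of $n^{c_0}$ per inequality.

\paragraph{A first attempt.}
A step from $y$ changes each linear function by roughly $\sigma$, so one could keep only the
hyperplanes within that distance of $y$. The anti-concentration bound of \cite{MV} shows that this
keeps about a $\sigma$ fraction of them. That is tight, for instance for a cube with many slightly
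tilted copies of each facet. We need the much smaller fraction $n^{-c_0}$.

\paragraph{Comparing inequalities with each other.}
Membership in $K$ depends only on the largest of the functions $\ell_j$. During a step,
$\ell_j-\ell_{j'}$ changes by roughly $\sigma|a_j-a_{j'}|$, which is tiny for nearly parallel
inequalities. Hence only the $h$-contenders at $y$ matter, for $h$ slightly larger than $\sigma$.
The cells let us find them approximately in $\tO(m)$ operations. We prove that, apart from
$\mathrm{poly}(n)$ exceptions, each index is a contender with probability below $n^{-c}$, for any
fixed $c$.

\paragraph{Proving the anti-concentration bound.}
Suppose that the gradients of many frequent contenders lie near a subspace of dimension $d$.
Using optimal transport, we reveal part of the randomness of the point so that what remains acts
like a nearly Gaussian vector in this subspace. A nearly Gaussian measure can have sharp edges in
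only a few directions at a time. It follows that an inverse-polynomial fraction of the gradients
lie near a subspace of dimension $n^{-\eta/4}d+O(1)$. After $O(1/\eta)$ repetitions the dimension
is constant, so many of the gradients lie in one small ball. We rescale that ball and repeat until
only one gradient is left.

\begin{remark}\label{rem:gap}
For large $m$, each annealing phase costs $\tO(mn^{1+\alpha})$, which is almost linear in the input
size. The remaining factor $\sqrt n$ is the number of phases. We do not know whether
$\tO(mn^{1+\alpha}+n^{C_\alpha})$ operations suffice in total.
\end{remark}

\paragraph{Organization of the rest of the paper.}
Section \ref{sec:sampling} proves the anti-concentration theorem and analyzes Algorithm
\ref{alg:sample}. Section \ref{sec:rounding} analyzes Algorithm \ref{alg:round} and proves Theorem
\ref{thm:main}. Section \ref{sec:corollaries} proves the corollaries.

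\section{Sampling from an isotropic position}\label{sec:sampling}

\subsection{Facts about logconcave distributions}

Logconcavity is preserved by marginals, convolutions, and conditioning on convex sets. We also use
the following known facts.

\begin{enumerate}
\item[(F1)] A logconcave distribution on $\R$ with mean $0$ and variance $1$ has density at most
$1$, and gives mass at most $e^{1-t}$ to $\{|x|>t\}$ \cite[Section 5]{LV07}.
\item[(F2)] If $X$ has logconcave density $e^{-V}$ on $\R^d$, then
$V(\E X)\le\E V(X)\le\inf V+d$ \cite{Fradelizi,BM}.
\item[(F3)] Let $X$ be logconcave in $\R^d$ with mean $0$ and covariance $I_d$, and let $G$ be a
standard Gaussian vector. Then $\E\|G\|\le C\log(d+1)\,\E\|X\|$ for every gauge $\|\cdot\|$,
symmetric or not, with $C$ universal. This is the comparison theorem of Bizeul and Klartag
\cite{BK}, combined with \cite{Klartag}.
\item[(F4)] For densities $f_0,f_1$ on $\R^d$, some gradient $\Psi$ of a convex function pushes
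$f_0$ to $f_1$ (the Brenier map). Let $H\succeq0$ be its almost-everywhere derivative. For
$\tau\in(0,1]$, the map $\Psi_\tau=(1-\tau)\,\mathrm{id}+\tau\Psi$ pushes $f_0$ to a density
$f_\tau$, and
\[
f_\tau(\Psi_\tau(x))\det\big((1-\tau)I_d+\tau H(x)\big)=f_0(x)
\]
for $f_0$-almost every $x$ \cite{McCann}.
\end{enumerate}

If $f$ is a logconcave density on $\R^d$ and $s\in(0,1)$, then
$f((1-s)x+sz)\ge f(x)(f(z)/\sup f)^s$. Integrating over $x\in E$ gives
\begin{equation}\label{eq:shrink}
\int_{(1-s)E+sz}f\ \ge\ (1-s)^d\Big(\frac{f(z)}{\sup f}\Big)^s\int_Ef .
\end{equation}

\subsection{Anti-concentration bounds for contenders}\label{sec:anti}

The notation in this subsection is independent of the parameters of the algorithms.

\begin{theorem}[\bf Few indices are frequent contenders]\label{thm:contenders}
For all $\eta\in(0,1]$ and $c\ge1$ there is a $C$ with the following property. Let $n\ge2$, and let
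$X$ be logconcave in $\R^n$ with mean $0$ and covariance $I_n$. Let $\ell_j(x)=a_j\cdot x-b_j$ be
finitely many affine functions with distinct gradients, such that
\[
\max_{j\ne j'}|a_j-a_{j'}|\le n^c\min_{j\ne j'}|a_j-a_{j'}|.
\]
Then at most $n^C$ indices are $n^{-\eta}$-contenders at $X$ with probability $n^{-c}$ or more.
\end{theorem}

\begin{remark}
For related bounds on maxima of linear functions, see \cite{CCK} in the Gaussian case and
\cite{Latala} in the logconcave case. The exponent $C$ must grow with $c/\eta$. To see this, take
$X$ uniform on $[-\sqrt3,\sqrt3]^n$ and $\ell_I(x)=\sum_{i\in I}(x_i-\sqrt3)$ for $|I|=s$. Each of
these $\binom ns$ functions is an $h$-contender with probability at least $(h/4s)^s$, for $h\le1$.
\end{remark}

We prove the theorem through four lemmas. Put $L=\log^3n$. In Lemmas \ref{lem:balls},
\ref{lem:inject} and \ref{lem:reduce}, $n$ is assumed to be sufficiently large in terms of the
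fixed constants only. The first lemma says that a logconcave measure has some mass near a typical
point of a slightly shrunken Gaussian.

\begin{lemma}\label{lem:balls}
Let $1\le d\le n$, and let $W$ be logconcave in $\R^d$ with mean $0$ and covariance $\Sigma$, where
$I_d/48\preceq\Sigma\preceq2I_d$. Then the set of $g$ with $\P(|W-g/L|\le1/n)\ge n^{-4d}$ has
standard Gaussian measure at least $3/4$.
\end{lemma}

\begin{proof}
Let $f$ be the density of $W$, let $V=\log(\sup f/f)$, and let $D=\{V\le2d\}$. By (F2),
$V(0)\le\E V(W)\le d$. Thus $D$ is a convex neighborhood of $0$; let $\|\cdot\|$ be its gauge.
If $V(z)<\infty$ and $u=1+V(z)/d$, then $V(z/u)\le V(z)/u+V(0)\le2d$ by convexity. Hence
$\|z\|\le1+V(z)/d$, and $\E\|W\|\le2$.

The vector $\Sigma^{1/2}G$ is distributed as $G/\sqrt{48}$ plus an independent centered Gaussian.
Jensen's inequality and (F3) therefore give
$\E\|G\|\le\sqrt{48}\,\E\|\Sigma^{1/2}G\|=O(\log n)$. So $\|G\|<L/2$ with probability at least $3/4$.

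Let $\|g\|<L/2$ and $s=1-n^{-2}$. Then $z=g/(sL)$ lies in $D$. Apply \eqref{eq:shrink} to this $z$
and to $E=2\sqrt d\,B$, which has mass at least $1/2$. The ball of radius $2\sqrt d/n^2\le1/n$
about $g/L$ then has mass at least $n^{-2d}e^{-2d}/2\ge n^{-4d}$.
\end{proof}

Next we extract a Gaussian vector from $X$. The important point is that the loss in (ii) depends on
$\tau d$ and not on $\tau n$.

\begin{lemma}\label{lem:inject}
Let $X$ be as in Theorem \ref{thm:contenders}, with density $f$. Let $U$ be a subspace of dimension
$d\ge1$, let $\theta\ge1/n$, and let $\tau\in(0,1/2]$. Let $(a_j)_{j\in J}$ be at most $n^{\log n}$
vectors with $|a_j|\le1$ and $\dist(a_j,U)\le\theta$. Then there are a point $w_0\in U$ and random
vectors $G\in U$ and $X'\in\R^n$, coupled with $X$, such that:
\begin{enumerate}
\item[(i)] almost surely, $|a_j\cdot G|\le L$ and $|a_j\cdot(X'-w_0-G/L)|\le2\theta L$ for all $j\in J$;
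\item[(ii)] with $Y=(1-\tau)X+\tau X'$, the pair $(G,Y)$ has a density on $U\times\R^n$ that is at
most $4n^{4\tau d}\gamma(g)f(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $U$, and let
\[
Z=\{x:|(a_j-Pa_j)\cdot x|\le\theta L\text{ for all }j\in J\}.
\]
By (F1), $\P(X\in Z)\ge1-|J|e^{1-L}\ge1/2$. Conditioned on $X\in Z$, each one-dimensional marginal
of $X$ has second moment at most $2$ and density at most $2$. The density bound forces its variance
to be at least $1/48$. Let $w_0=\E[PX\mid X\in Z]$. Lemma \ref{lem:balls} then applies to the
conditional law of $PX-w_0$.

Let $\mathcal G$ consist of those $g$ in the set of Lemma \ref{lem:balls} that also satisfy
$\max_j|a_j\cdot g|\le L$. By a union bound, $\mathcal G$ has Gaussian measure at least $1/2$.
Let $G$ be a standard Gaussian in $U$ conditioned on $\mathcal G$, independent of $X$.
For $g\in\mathcal G$, round $g/L$ to a point $\hat g$ of a fixed lattice in $U$ with
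$|\hat g-g/L|\le1/n$, and set
\[
E_g=\{x\in Z:|Px-w_0-\hat g|\le2/n\}.
\]
There are only countably many such sets, and $\P(X\in E_g)\ge n^{-4d}/2$. Given $G=g$, let
$X'=\Psi(X)$, where $\Psi$ is the Brenier map from $f$ to $f$ conditioned on $E_g$.

Since $X'\in E_G$, we have $|a_j\cdot(X'-w_0-G/L)|\le3/n+\theta L\le2\theta L$. This proves (i).

For (ii), fix $g$ and use (F4) with $f_0=f$ and $f_1=f1_{E_g}/\P(X\in E_g)$. Since
$\det((1-\tau)I_n+\tau H)\ge(\det H)^\tau$ and $f$ is logconcave,
\[
f_\tau(\Psi_\tau(x))\le f(x)^{1-\tau}f_1(\Psi(x))^\tau\le\P(X\in E_g)^{-\tau}f(\Psi_\tau(x)).
\]
So the density of $Y$ given $G=g$ is at most $2n^{4\tau d}f$. The density of $G$ is at most $2\gamma$.
\end{proof}

The next lemma restricts the directions in which a nearly Gaussian measure can have sharp edges.
Its first step is a variant of the transport proofs of Gaussian inequalities in \cite{Cordero}.

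\begin{lemma}\label{lem:edges}
Let $\nu\le M\gamma$ be a probability density on $\R^d$, let $0<w\le2^{-8}$, and let $p\in(0,1]$.
Let $(s_j)_{j\in J}$ be finitely many affine functions with gradients $v_j$, where $0<|v_j|\le1$.
Suppose that $\nu(s_j\ge0)=1$ and $\nu(s_j<w)\ge p$ for every $j$. Then at least $p|J|/4$ of the
$v_j$ lie within distance $2(w\log(2/p))^{1/4}$ of one subspace of dimension at most
$8\log(4\sqrt M/p)/\log(1/w)$.
\end{lemma}

\begin{proof}
Let $G\sim\gamma$, and use (F4) with $f_0=\gamma$ and $f_1=\nu$.

\emph{The matrix $H$ has few small eigenvalues.} By logconcavity of $\gamma$,
\[
\gamma(\Psi_{1/2}(g))^2\ge\gamma(g)\gamma(\Psi(g))\ge\frac{\gamma(g)\nu(\Psi(g))}{M}
=\frac{\gamma(g)^2}{M\det H(g)}.
\]
Since $\Psi_{1/2}(G)$ has density $f_{1/2}$, it follows that
\[
1\ge\E\,\frac{\gamma(\Psi_{1/2}(G))}{f_{1/2}(\Psi_{1/2}(G))}
=\E\Big[\frac{\gamma(\Psi_{1/2}(G))}{\gamma(G)}\det\frac{I_d+H}2\Big]
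\ge\frac1{\sqrt M}\,\E\det\frac{H^{1/2}+H^{-1/2}}2 ,
\]
where $H=H(G)$. By Markov's inequality, the last determinant is at most $4\sqrt M/p$ on an event
$\mathcal E$ of probability at least $1-p/4$. Each eigenvalue of $H$ contributes a factor of at
least $1$ to this determinant. An eigenvalue below $\sqrt w$ contributes at least
$w^{-1/4}/2\ge w^{-1/8}$. So on $\mathcal E$ there are at most $8\log(4\sqrt M/p)/\log(1/w)$
eigenvalues below $\sqrt w$.

\emph{Near an edge, $H$ is small in the normal direction.} Fix $j$. Put $e=v_j/|v_j|$,
$\psi(g)=(w-s_j(\Psi(g)))_+$ and $\mathcal E_j=\{s_j(\Psi(G))<w\}$. Then $\P(\mathcal E_j)\ge p$, and
$0\le\psi\le w$ almost everywhere. Because $\Psi$ is the gradient of a convex function, $\psi$ is
nonincreasing along lines in direction $e$. Its derivative along them is almost everywhere
$-e^\top Hv_j1_{\mathcal E_j}$. The singular part of the derivative of a monotone function has the
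same sign, so Gaussian integration by parts on each line gives
\[
\E[v_j^\top Hv_j1_{\mathcal E_j}]\le-|v_j|\,\E[(e\cdot G)\psi(G)]\le w\,\E[|e\cdot G|1_{\mathcal E_j}].
\]
For $t>0$, Jensen's inequality gives $\exp(t\,\E[|e\cdot G|\mid\mathcal E_j])\le2e^{t^2/2}/p$.
Optimizing over $t$, we get $\E[v_j^\top Hv_j\mid\mathcal E_j]\le w\sqrt{2\log(2/p)}$.
Hence, with probability at least $p/2$,
\begin{equation}\label{eq:flat}
v_j^\top Hv_j\le2w\sqrt{2\log(2/p)}.
\end{equation}

For each $j$, the event $\mathcal E$ and \eqref{eq:flat} hold together with probability at least
$p/4$. By averaging, some outcome in $\mathcal E$ satisfies \eqref{eq:flat} for at least $p|J|/4$
indices. For this outcome, let $U'$ be the span of the eigenvectors of $H$ with eigenvalue below
$\sqrt w$. The lemma follows from $\sqrt w\,\dist(v_j,U')^2\le v_j^\top Hv_j$.
\end{proof}

Combining the last two lemmas gives the dimension reduction.

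\begin{lemma}\label{lem:reduce}
Fix $\eta\in(0,1]$, $c\ge1$ and $\beta\in(0,\eta/2]$, and put $p=n^{-c}$. Let $X$ be as in Theorem
\ref{thm:contenders}. Let $(\ell_j)_{j\in J}$ be at most $n^{\log n}$ affine functions with
gradients $|a_j|\le1$, such that
\begin{equation}\label{eq:near}
\P\Big(\ell_j(X)\ge\max_{j'\in J}\ell_{j'}(X)-n^{-\eta}\Big)\ge p\qquad\text{for all }j\in J.
\end{equation}
Suppose that all the $a_j$ are within $n^{-\beta}$ of a subspace $U$ of dimension $d$. Then at
least $p^2|J|/32$ of them are within $n^{-\beta/5}$ of a subspace of dimension at most
$n^{-\eta/4}d+16(2c+1)/\beta$.
\end{lemma}

\begin{proof}
We may assume $d\ge1$. Apply Lemma \ref{lem:inject} with $\theta=n^{-\beta}$ and
$\tau=n^{-\eta/2}\le\theta$. Since $(1-\tau)X=Y-\tau X'$, part (i) gives
\[
\Big|\frac{(1-\tau)L}{\tau}\,\ell_j(X)-\phi_j^Y(G)\Big|\le2\theta L^2,
\quad\text{where}\quad
\phi_j^y(g)=\frac L\tau\big(a_j\cdot y-(1-\tau)b_j\big)-L\,a_j\cdot w_0-a_j\cdot g .
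\]
As $n^{-\eta}/\tau\le\theta$, the event in \eqref{eq:near} implies
\begin{equation}\label{eq:near2}
\phi_j^Y(G)\ge\max_{j'\in J}\phi_{j'}^Y(G)-5\theta L^2 .
\end{equation}

\emph{Fixing $Y$.} Call $y$ good if the density of $Y$ at $y$ exceeds $pf(y)/4$. Then $Y$ is good
with probability at least $1-p/4$. For good $y$, part (ii) bounds the density of $G$ given $Y=y$ by
$(16/p)n^{4\tau d}\gamma$. For each $j$, with probability at least $p/2$ over $Y$, the conditional
probability of \eqref{eq:near2} is at least $p/2$. By averaging, there are a good $y$ and a set
$J_1\subseteq J$ with $|J_1|\ge p|J|/4$ such that, given $Y=y$, \eqref{eq:near2} has probability at
least $p/2$ for every $j\in J_1$. From now on we condition on $Y=y$.

\emph{Passing to the epigraph.} Let $\Phi=\max_{j\in J}\phi_j^y$. Subtracting a common constant
from the $\phi_j^y$, we may assume $\Phi(0)=0$. Then $|\Phi(G)|\le L$ by (i). Let
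$z=\Phi(G)/L+\theta\xi$, where $\xi$ is independent and uniform on $[0,1]$. Then $|z|\le2$, and the
one-dimensional Gaussian density exceeds $1/20$ on $[-2,2]$. So the density of $(G,z)$ on
$U\times\R$ is at most $M\gamma$, with $M=320\,n^{4\tau d+c+\beta}$.

The affine function $s_j(g,z)=\frac12(z-\phi_j^y(g)/L)$ is almost surely nonnegative, and its
gradient is $(Pa_j/2L,\,1/2)$. On the event \eqref{eq:near2} it is less than $w=3\theta L$.
Apply Lemma \ref{lem:edges} to $(s_j)_{j\in J_1}$, with $p/2$ in place of $p$. For large $n$ we have
$\log(1/w)\ge\frac\beta2\log n$ and $8\sqrt M/p\le n^{2\tau d+2c+1}$. The resulting subspace thus
has dimension at most
\[
\frac{16}\beta(2\tau d+2c+1)\le n^{-\eta/4}d+\frac{16(2c+1)}\beta .
\]
Let $U'$ be its projection to $U$. At least $p|J_1|/8\ge p^2|J|/32$ indices satisfy
\[
\dist(a_j,U')\le\theta+4L\big(w\log(4/p)\big)^{1/4}\le n^{-\beta/5}.\qedhere
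\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contenders}]
By a packing bound, the family has at most $(2n^c+1)^n$ members. So any bounded range of $n$ is
handled by enlarging $C$, and we may assume that $n$ is large. Call an index \emph{frequent} if it
is an $n^{-\eta}$-contender at $X$ with probability at least $n^{-c}$. The diameter of a set of
indices means the diameter of its set of gradients.

Let $J$ be a set of at most $n^{\log n}$ frequent indices, with diameter $\Delta>0$. Subtract one of
its functions from all of them and divide by $\Delta$. The new functions have gradients in $B$ and
satisfy \eqref{eq:near}. Every subfamily satisfies \eqref{eq:near} as well.

Put $s=\lceil4/\eta\rceil$ and $\beta_i=5^{-i}\eta/2$. Starting from $U=\R^n$, apply Lemma
\ref{lem:reduce} with $\beta=\beta_0,\dots,\beta_{s-1}$ in turn. At least a fraction
$(n^{-2c}/32)^s$ of the gradients end up within $n^{-\beta_s}$ of a subspace of dimension at most
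$d_1=1+16s(2c+1)/\beta_s$. The unit ball of this subspace is covered by $(3n^{\beta_s})^{d_1}$ balls
of radius $n^{-\beta_s}$, and we pick the ball containing the most projected gradients. Undoing the
scaling, we find a subset of $J$ with at least $n^{-C_1}|J|$ elements and diameter at most
$4n^{-\beta_s}\Delta\le n^{-\beta_s/2}\Delta$. Here $C_1$ depends only on $\eta$ and $c$.

Repeat this $t=\lfloor2c/\beta_s\rfloor+1$ times, stopping early if one index remains. After $t$
rounds the diameter is less than $n^{-c}\Delta$, so by the separation hypothesis one index remains
in any case. Hence $|J|\le n^C$ with $C=C_1t$. If there were more than $n^C$ frequent indices, we
could choose $J$ of size $\lfloor n^C\rfloor+1\le n^{\log n}$, which is a contradiction.
\end{proof}

\subsection{Bounding the number of inequalities kept}

We return to the parameters of Section \ref{sec:algorithms}. Call an input to Algorithm
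\ref{alg:sample} \emph{admissible} if
\begin{itemize}
\item $\pi\propto e^{-q}1_K$ is in $2000$-isotropic position;
\item the coefficients of $q$ are at most $\epsilon_0^{-2}$ in absolute value;
\item the points are independent, with a common law $\nu$ satisfying $\int\nu^2/\pi\le e$.
\end{itemize}
We assume this for the rest of Section \ref{sec:sampling}. Let $X\sim\pi$ and $Y=X+\sigma\xi$, with
$\xi$ an independent standard Gaussian vector. The law $\pi^y$ of $X$ given $Y=y$ is $\Gamma_y$
conditioned on $K$. Applying (F1) to each coordinate of $X$ and of $\xi$ gives
\begin{equation}\label{eq:tail}
\P(|X|>\rho\text{ or }|Y|>2\rho)\le\epsilon_0^2 .
\end{equation}

Let $\mathcal V=\{\tilde a_j-\tilde a_{j'}:j\ne j'\in J_0\}$. Every $v\in\mathcal V$ has
$\zeta/n\le|v|\le3$. Call $\Pi$ \emph{good} if $|v|\le|\Pi v|\le2|v|$ for all $v\in\mathcal V$.
By the Johnson--Lindenstrauss lemma \cite{JL}, $\Pi$ is good with probability at least
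$1-\epsilon_0$. The next proof uses the shifted-grid argument of \cite{Chan}.

\begin{lemma}\label{lem:kept}
Fix a good $\Pi$. For every $y$, the set $S(y)$ contains all the $h$-contenders at $y$ of the family
$(\tilde\ell_j)_{j\in J_0}$. Moreover, $\P(j\in S(Y))\le n^{-2c_0}$ for all but $n^C$ indices $j$,
where $C$ depends only on $\eta$.
\end{lemma}

\begin{proof}
If $j$ and $j'$ share a cell, then $|\tilde a_j-\tilde a_{j'}|$ is at most its width. This proves
the first claim.

Conversely, let $v=\tilde a_j-\tilde a_{j'}\in\mathcal V$, and take the power of two $\Delta$ with
$|\Pi v|\le\Delta<2|\Pi v|$. In any one coordinate, at most one of the $k+1$ grids at scale $\Delta$
separates $\Pi\tilde a_j$ from $\Pi\tilde a_{j'}$. There are $k$ coordinates, so some grid does not
separate them. Thus $j$ and $j'$ share a cell of width at most $\kappa|v|$. It follows that every
member of $S(y)$ is a $\kappa h$-contender at $y$.

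The vector $Y$ is logconcave, and its covariance $\Sigma$ lies between $2000^{-2}I_n$ and
$2\cdot2000^2I_n$. In coordinates where $Y$ has mean $0$ and covariance $I_n$, the gradients are
$\Sigma^{1/2}\tilde a_j$. Since $\kappa h|v|\le n^{-\eta}|\Sigma^{1/2}v|$, the members of $S(Y)$ are
$n^{-\eta}$-contenders in these coordinates. The ratio of the largest to the smallest distance
between gradients is at most $6\cdot2000^2\,n/\zeta\le n^{2c_0+29}$. Apply Theorem
\ref{thm:contenders} with $c=2c_0+29$.
\end{proof}

\subsection{Bounding the probability of rejection}

The dropped inequalities are redundant near $y$. We must also rule out that dropping them adds much
mass far from $y$. Logconcavity does this.

\begin{lemma}\label{lem:reject}
Fix a good $\Pi$. Let $\mathrm{rej}(y)$ be the probability that an exact sample from $\Gamma_y$
conditioned on $K_{S(y)}\cap\rho B$ lies outside $K$. Then $\E\,\mathrm{rej}(Y)=\tO(n^{-2c_0})$.
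\end{lemma}

\begin{proof}
Fix $y$ and write $S=S(y)$. Let $F(x)=\max_{j\in[m]}(a_j\cdot x-b_j)$, and let $F_S$ be the same
maximum taken over $S$. For $u\ge1$ define
\begin{align*}
E_u&=\{x\in\rho B:\ |v\cdot(x-y)|\le uh|v|/2\ \text{ for all }v\in\mathcal V\},\\
C_u&=\{x\in E_u:\ F_S(x)\le2\zeta\rho\,(u-3)\}.
\end{align*}
The set $\{(x,u):x\in C_u\}$ is convex, so $u\mapsto\Gamma_y(C_u)$ is logconcave. We need three
inclusions.

First, $C_1$ contains $D_y=\{x\in E_1:F(x)\le-4\zeta\rho\}$, because $F_S\le F$.

Second, $C_2\subseteq K\cap\rho B$. Indeed, let $x\in C_2$, and let $j\in J_0$ maximize
$\tilde\ell_j(x)$. By the choice of $J_0$, it also maximizes over $[m]$. As $x\in E_2$, the index
$j$ is an $h$-contender at $y$, and so $j\in S$. On $\rho B$, rounding the normals changes each
function by at most $\zeta\rho$. Hence $F(x)\le F_S(x)+2\zeta\rho\le0$.

Third, if $|y|\le2\rho$, then $K_S\cap\rho B\subseteq C_{u^\star}$ for $u^\star=6\rho/h$.

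Put $\beta(y)=1-\pi^y(D_y)$. The first two inclusions give
$\Gamma_y(C_1)\ge(1-\beta(y))\Gamma_y(K)\ge(1-\beta(y))\Gamma_y(C_2)$. For $|y|\le2\rho$ and
$\beta(y)<1$, logconcavity now yields
\[
1-\mathrm{rej}(y)\ge\frac{\Gamma_y(C_2)}{\Gamma_y(C_{u^\star})}\ge(1-\beta(y))^{u^\star-2}\ge1-u^\star\beta(y).
\]
Together with \eqref{eq:tail}, this gives $\E\,\mathrm{rej}(Y)\le\epsilon_0^2+u^\star\,\P(X\notin D_Y)$.

It remains to bound $\P(X\notin D_Y)$. Since $Y-X=\sigma\xi$ and $h/2\sigma=3\sqrt\Lambda$, a union
bound and \eqref{eq:tail} show that $X\notin E_1$ with probability at most $\epsilon_0$. By (F1),
each slack $b_j-a_j\cdot X\ge0$ has density at most $2000$, so its mean is at least $1/4000$.
Hence $F(\E X)\le-1/4000$. Put $s=16000\,\zeta\rho$. If $s<1$, then $F\le-4\zeta\rho$ on
$(1-s)K+s\,\E X$. By \eqref{eq:shrink} and (F2), this set has mass at least
$(1-s)^ne^{-sn}\ge1-2sn$. So $\P(X\notin D_Y)\le\epsilon_0+2sn$, which is also trivially true if
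$s\ge1$. We conclude that $\E\,\mathrm{rej}(Y)=\tO(n^{2+\eta}\zeta)=\tO(n^{-2c_0})$.
\end{proof}

\subsection{Bounding the accuracy and the running time}

The \emph{proximal sampler} of Lee, Shen and Tian \cite{LST} moves from $x$ to $y=x+\sigma\xi$, and
then to an exact sample from $\pi^y$. If $\pi$ has Poincar\'e constant $C_P$, each step divides the
$\chi^2$-divergence from $\pi$ by at least $1+\sigma^2/C_P$ \cite{CCSW,KVZ}. In our setting
$C_P=O(\log n)$ by \cite{Klartag}. So the kernel $\mathsf P$ that makes $T$ steps satisfies
\begin{equation}\label{eq:mix}
\|\nu'\mathsf P-\pi\|_{\mathrm{TV}}\le\epsilon_0\Big(\int\nu'^2/\pi\Big)^{1/2}
\qquad\text{for every density }\nu'.
\end{equation}

\begin{lemma}\label{lem:sampler}
On an admissible input, Algorithm \ref{alg:sample} can be coupled with $N'$ independent runs of the
proximal sampler so that they agree except with probability $10NT\epsilon_0$. Its expected number
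of operations is
\[
\tO\big(N'(mn^{3\eta}+n^C)\big),
\]
where $C$ depends only on $\eta$. On any input, it uses at most $n^{c_0}$ times this bound.
\end{lemma}

\begin{proof}
Let $(X_t,Y_t)$ be the iterates of the proximal sampler started from $\nu$. The $\chi^2$-divergence
does not increase along the chain. So, by Cauchy--Schwarz, every function $0\le\psi\le1$ satisfies
\begin{equation}\label{eq:warm}
\E\,\psi(X_t,Y_t)\le\sqrt{e\,\E\,\psi(X,Y)}.
\end{equation}

Suppose that Steps \ref{step:propose} and \ref{step:redo} sampled exactly. Since
$K\subseteq K_{S(y)}$, an accepted point has the law $\pi^y$ conditioned on $\rho B$, and so does a
redrawn point. This holds whatever $\Pi$ and $S(y)$ are. The algorithm can therefore follow the
proximal sampler until the latter leaves $\rho B$. By \eqref{eq:tail} and \eqref{eq:warm}, each
iterate has $|X_t|>\rho$ or $|Y_t|>2\rho$ with probability at most $2\epsilon_0$.

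When $|y|\le2\rho$, the hypotheses of Lemma \ref{lem:blackbox} hold. The coefficient bound follows
from \eqref{eq:small}, and $K\cap\rho B$ contains the ball of radius $1/4000$ about $\E X$. Each call
can then be coupled with an exact sample except with probability $\epsilon_0^3$. A union bound
proves the first claim.

The cells are built by sorting, in $\tO(mn)$ operations. In each of the $T$ rounds, the two matrix
products cost $O_\eta(N'(mn^\eta+n^C))$ by Lemma \ref{lem:mm}. Each index lies in $\tO(1)$ cells,
so finding $S(y)$ costs $\tO(m)$ per point. The calls to Lemma \ref{lem:blackbox} for one point cost
\[
\tO(n^{c_0})\cdot\big(|S(y)|+m\cdot1_{\text{rejection}}\big),
\]
which is never more than $\tO(mn^{c_0})$. This proves the last claim.

For good $\Pi$, Lemmas \ref{lem:kept} and \ref{lem:reject} together with \eqref{eq:warm} give
\[
\E|S(Y_t)|\le n^C+2mn^{-c_0},\qquad \E\,\mathrm{rej}(Y_t)=\tO(n^{-c_0}).
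\]
By \eqref{eq:small}, the probability that $\Pi$ is not good or that the coupling fails is at most
$n^{-c_0}$. So these calls cost $\tO(m+n^{C+c_0})$ in expectation per point and round. Multiply by
$T=\tO(n^{2\eta})$ and enlarge $C$.
\end{proof}

\section{Rounding a polytope}\label{sec:rounding}

\subsection{Bounding the warmness of the start in Algorithm \ref{alg:round}}

Let $Z(\lambda)=\int_Ke^{-\lambda|x|^2}dx$. The first part of the next lemma is the standard
annealing estimate \cite{LV06,LV06b}. We include its short proof.

\begin{lemma}\label{lem:anneal}
For $1\le i\le i^\star$ we have $\int\pi_{i-1}^2/\pi_i\le e$. Any affine map that puts $\pi_{i-1}$
in $2$-isotropic position puts $\pi_i$ in $2000$-isotropic position.
\end{lemma}

\begin{proof}
The function $\lambda^nZ(\lambda)=\int_{\lambda K}e^{-|x|^2/\lambda}dx$ is logconcave in $\lambda$,
because it is a marginal of a logconcave function of $(x,\lambda)$. With $s=1/\sqrt n$, this gives
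\[
\int\frac{\pi_{i-1}^2}{\pi_i}=\frac{Z((1+2s)\lambda_i)\,Z(\lambda_i)}{Z((1+s)\lambda_i)^2}
\le\Big(\frac{(1+s)^2}{1+2s}\Big)^n\le(1+s^2)^n\le e.
\]
In particular $\|\pi_{i-1}-\pi_i\|_{\mathrm{TV}}\le\frac12\sqrt{e-1}\le2/3$.

Apply the affine map and project both distributions onto a unit vector. Let $\mu_1,\mu_2$ be the
means and $s_1,s_2$ the standard deviations of the projections. The interval $\mu_1\pm3s_1$ has mass
at least $8/9$ under the first, hence at least $2/9$ under the second. By (F1), $2/9\le6s_1/s_2$, so
$s_2\le27s_1$. By symmetry $s_1\le27s_2$. The same interval must meet $\mu_2\pm3s_2$, because
$2/9+8/9>1$. Since $s_1\in[1/2,2]$ and $|\mu_1|\le1/5$, we get $s_2\in[1/54,54]$ and $|\mu_2|\le200$.
\end{proof}

\subsection{Bounding the success probability and the running time of Algorithm \ref{alg:round}}

We use the standard bound on the number of samples needed to estimate a covariance matrix.

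\begin{lemma}[\cite{Rudelson,LV07}]\label{lem:cov}
There is a universal $C$ such that, with probability at least $1-\epsilon_0$, the frame of
$Cn\log^C(n/\epsilon_0)$ or more independent samples from a logconcave distribution on $\R^n$ puts
that distribution in $2$-isotropic position.
\end{lemma}

\begin{lemma}\label{lem:round}
The group $\mathcal X$ output by Algorithm \ref{alg:round} is within TV distance
$\sqrt{\epsilon_0}$ of $N$ independent uniform points in $K$. Except with probability
$\sqrt{\epsilon_0}$, for every $i$ both frames used in phase $i$ put $\pi_i$ in $2000$-isotropic
position. The expected number of operations is $\tO\big(p\,(mn^{0.5+\alpha}+n^{C_\alpha})\big)$.
\end{lemma}

\begin{proof}
By Markov's inequality, a draw from $\mathcal N(0,I_n/2\lambda_0)$ lies in $B\subseteq K$ except
with probability $\epsilon_0$. So the initial points are within TV distance $2N\epsilon_0$ of
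$\pi_0^{\otimes2N}$.

Consider one call to Algorithm \ref{alg:sample} in phase $i$. Suppose first that the two groups are
independent and have exactly their intended laws. That is, the moving group has law
$\pi_{i-1}^{\otimes N}$, and the other has law $\pi_{i-1}^{\otimes N}$ or $\pi_i^{\otimes N}$.
Condition on the other group. By Lemmas \ref{lem:cov} and \ref{lem:anneal}, except with probability
$\epsilon_0$ its frame puts $\pi_i$ in $2000$-isotropic position. In that case $|\hat\mu|$ and
$\|\hat\Sigma^{1/2}\|$ are $O(R)$. So $q(x)=\lambda_i|\hat\mu+\hat\Sigma^{1/2}x|^2$ has coefficients
$O(nR^2/\epsilon_0)\le\epsilon_0^{-2}$, and the input is admissible.

By Lemma \ref{lem:sampler} and \eqref{eq:mix}, the conditional law of the moved group is then
within $12NT\epsilon_0$ of $\pi_i^{\otimes N}$. Hence, after the call, the joint law of the two
groups is within $13NT\epsilon_0$ of the product of their intended laws.

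By induction and the triangle inequality, at all times the actual joint law is within
$30\,i^\star NT\epsilon_0$ of the intended product. Also $\lambda_{i^\star}|x|^2\le\epsilon_0$ on
$K$, so $\pi_{i^\star}$ is within $\epsilon_0$ of the uniform distribution. The first two claims
follow from \eqref{eq:small} and a union bound over the calls.

Changing frames costs one product of $A$ with an $n\times n$ matrix, plus $O(mn+Nn^2)$ operations.
Each call can be coupled with a call on an admissible input, except with probability
$\sqrt{\epsilon_0}\le n^{-c_0}$. By the two cost bounds in Lemma \ref{lem:sampler}, its expected cost
is $\tO(N(mn^{3\eta}+n^C))$. There are $2i^\star=\tO(\sqrt n)$ calls, $N=\tO(p)$, and $3\eta=\alpha$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Run Algorithm \ref{alg:round} with $p=n$ and with $\epsilon^2/8$ in place of $\epsilon$. By Lemmas
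\ref{lem:round} and \ref{lem:cov}, its output solves Problem \ref{problem} except with probability
$\sqrt{\epsilon_0}+\epsilon_0\le\epsilon^2/8$. Its expected cost is at most some
$\mathcal T=\tO(mn^{1.5+\alpha}+n^{C_\alpha})$, after enlarging $C_\alpha$.

Make $\lceil\log_2(2/\epsilon)\rceil$ independent runs, stop each after $2\mathcal T$ operations,
and return the result of the first run that ends within its budget. By Markov's inequality, no run
ends within its budget with probability at most $\epsilon/2$. The probability that some run would
abort or give a wrong answer if left to finish is at most
$\lceil\log_2(2/\epsilon)\rceil\epsilon^2/8\le\epsilon/2$.
\end{proof}

\section{Proofs of corollaries for volume computation and sampling}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
It suffices to succeed with probability $0.9$ within the stated \emph{expected} cost. We can then
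stop each run at ten times that cost and take the median of $O(\log(2/\epsilon))$ runs.

Take $p=\lceil n/\delta^2\rceil$. Run Algorithm \ref{alg:round}, keeping these parameters but using
groups of only $\lceil c_2n\Lambda^{c_2}\rceil$ points. The proof of Lemma \ref{lem:round} is
unchanged. At expected cost $\tO(mn^{1.5+\alpha}+n^{C_\alpha})$, and except with probability
$\sqrt{\epsilon_0}$, we obtain for each $i$ a frame that puts $\pi_i$ in $2000$-isotropic position.
Fix these frames.

Let $N'=\max(n,\lceil10^4i^\star/\delta^2\rceil)\le N$. Draw $N'$ fresh points from
$\mathcal N(0,I_n/2\lambda_0)$ and move them through $\pi_1,\dots,\pi_{i^\star}$ by Algorithm
\ref{alg:sample} in these frames. As in Lemma \ref{lem:round}, the expected cost is
$\tO(N'\sqrt n\,(mn^\alpha+n^C))$, which is within the stated bound. Let $W_i$ be the average of
$e^{-(\lambda_{i-1}-\lambda_i)|x|^2}$ over the points after phase $i$. Output
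\[
\Big(\int_{\R^n}e^{-\lambda_0|x|^2}dx\Big)\Big/\prod_{i=1}^{i^\star}W_i .
\]
The numerator is within a factor $1+2\epsilon_0$ of $Z(\lambda_0)$, and $Z(\lambda_{i^\star})$ is
within the same factor of $\mathrm{Vol}(K)$. Also, $W_iZ(\lambda_i)/Z(\lambda_{i-1})$ is the average
of $\pi_{i-1}/\pi_i$ over the points. So we must show that the product of these averages is close
to $1$.

By Lemma \ref{lem:sampler}, up to probability $\sqrt{\epsilon_0}$ we may replace the trajectories by
independent copies of the exact chain $X_0\sim\pi_0$, $X_i\sim\mathsf P_i(X_{i-1},\cdot)$, where
$\mathsf P_i$ is the kernel in \eqref{eq:mix} for $\pi_i$. The law of $X_i$ is within
$2i\epsilon_0$ of $\pi_i$. Let $M=\epsilon_0^{-1/4}$ and $w_i=\min(\pi_{i-1}/\pi_i,M)$. By Lemma
\ref{lem:anneal},
\[
1-e/M\le\int w_i\pi_i\le1,\qquad\int w_i^2\pi_i\le e.
\]
The truncation affects one of the averages with probability at most
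$N'i^\star(e/M^2+2i^\star\epsilon_0)\le0.001$.

For $i<i^\star$, the density $\nu'\propto w_i\pi_i$ satisfies $\int\nu'^2/\pi_{i+1}\le4eM^2$. By
\eqref{eq:mix}, the chain started from $\nu'$ at time $i$ is within $O((M+i^\star)\epsilon_0)$ of
$\pi_j$ at every time $j>i$. Since $0\le w_i,w_j\le M$, it follows that
\[
|\mathrm{Cov}(w_i(X_i),w_j(X_j))|=O(i^\star M^2\epsilon_0).
\]
Let $1+e_i$ be the average of $w_i(X_i)$ over the $N'$ copies. By the bounds above and
\eqref{eq:small}, we have $\E e_i^2\le3/N'+\epsilon_0^{1/3}$, and $|\E e_ie_j|\le\epsilon_0^{1/3}$
for $i\ne j$. So $\E\sum_ie_i^2$ and $\E(\sum_ie_i)^2$ are both at most
$4i^\star/N'\le4\cdot10^{-4}\delta^2$.

By Markov's inequality, with probability at least $0.92$ we have both $|\sum_ie_i|\le\delta/10$ and
$\sum_ie_i^2\le\delta^2/100$. Then $|\log\prod_i(1+e_i)|\le\delta/10+\delta^2/100$, and the output is
within a factor $1+\delta$ of $\mathrm{Vol}(K)$. The total failure probability is less than $0.1$.
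\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sampling}]
Run Algorithm \ref{alg:round} and return the first $p$ points of $\mathcal X$. The accuracy and the
expected cost are given by Lemma \ref{lem:round}.
\end{proof}

\end{document}
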